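# Random Polytopes, Floating Bodies, and Hilbert Volume for Subanalytic Convex Bodies

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $K$ be a convex body in $\mathbf R^d$, $d\ge2$, and let $K_N$ be the convex hull of $N$ independent uniform random points of $K$. Write $f_j(K_N)$ for its number of $j$-dimensional faces and $|\cdot|$ for volume. For $x\in K$, let $v(x)$ be the least volume of $K\cap H$ over closed half-spaces $H$ containing $x$. The set
$$K(t)=\{x\in K: v(x)\le t\}$$
is called the *wet part* of $K$, and its complement is the floating body. Bárány and Larman [BaL] and Bárány [Ba] proved that for large $N$ and $0\le j<d$,
$$\mathbf E\,|K\setminus K_N|\asymp |K(1/N)|,\qquad \mathbf E f_j(K_N)\asymp N\,|K(1/N)|. \tag{1.1}$$
Here $A\asymp B$ means $A\lesssim B\lesssim A$, with constants that may depend on $K$.

The problem of finding the order of these quantities goes back to Rényi and Sulanke [RS], and its two extreme cases are well understood. For polytopes, $\mathbf E f_0(K_N)$ has order $(\log N)^{d-1}$ [BaL], [BaBu]. For bodies of positive affine surface area it has order $N^{(d-1)/(d+1)}$ [Sc]. Most convex bodies, in the Baire sense, oscillate between the extremes [BaL], so some regularity must be assumed. Besau, Gusakova and Thäle [BGT] found the intermediate orders for products of Euclidean balls, and theirs is the closest earlier work known to us. None of these results covers, for example, a general spectrahedron.

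In this paper we find the order for every subanalytic convex body, and so for every semialgebraic one. It depends on two integers, which we now define.

**Definition.** A point $p\in\partial K$ is *regular* if near $p$ the boundary is a $C^2$ hypersurface whose second fundamental form has constant rank. We write $\rho(K)$ for the largest such rank.

When $K$ is subanalytic, the regular points are open and of full measure in $\partial K$. Put the origin in the interior of $K$, and write the tangent hyperplane at a regular point $p$ as $\{x:\langle x,y(p)\rangle=1\}$. The set $Y(K)$ of all such $y(p)$ has dimension $\rho(K)$. For $y\in Y(K)$, let $F(y)=\{x\in K:\langle x,y\rangle=1\}$. We always regard a face as a convex body in its own affine hull. Lemma 3.1 will show that $\rho(F(y))\le\rho(K)$.

**Definition.** Let $\rho\ge\rho(K)$. If $K$ is a point or $\rho(K)<\rho$, put $m_\rho(K)=0$. Otherwise put $m_\rho(K)=1+j$, where $j$ is the largest integer for which
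$$\{y\in Y(K): m_\rho(F(y))\ge j\}$$
has dimension $\rho$. We write $m(K)=m_{\rho(K)}(K)$.

Thus $m(K)$ counts how many times one can pass to a generic tangent face before the rank drops. Each passage lowers the dimension by $\rho+1$ (Lemma 4.1), so $1\le m(K)\le d/(\rho(K)+1)$.

**Theorem 1.1.** *Let $K$ be a subanalytic convex body, $\rho=\rho(K)$ and $m=m(K)$. Then as $t\to0$,*
$$|K(t)|\asymp t^{\frac{2}{\rho+2}}\,(\log 1/t)^{m-1}. \tag{1.2}$$

**Theorem 1.2.** *In the same setting, for $0\le j<d$,*
$$\mathbf E f_j(K_N)\asymp N^{\frac{\rho}{\rho+2}}(\log N)^{m-1},\qquad \mathbf E|K\setminus K_N|\asymp N^{-\frac{2}{\rho+2}}(\log N)^{m-1}. \tag{1.3}$$
*The pairs $(\rho,m)$ that occur in $\mathbf R^d$ are exactly $(0,d)$ and the pairs with $\rho\ge1$, $m\ge1$ and $m(\rho+1)\le d$.*

**Proof.** Equation (1.3) follows from (1.1) and (1.2). If $\rho=0$, then $Y(K)$ is finite, $K$ is a polytope, and $m=d$. For $\rho\ge1$, take the product of $m$ balls of dimension $\rho+1$ with a cube of dimension $d-m(\rho+1)$. A tangent face of rank $\rho$ is obtained by replacing one of the balls with a point, so this body has the invariants $(\rho,m)$. ∎

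So the orders found in [BGT] for products of balls are the only ones possible in the subanalytic category. Here are three further examples.

* For the $n\times n$ complex density matrices, a tangent hyperplane is determined by a complex line, and the tangent faces are the bodies of $(n-1)\times(n-1)$ density matrices. Hence $\rho=2n-2$, $m=1$ and $\mathbf Ef_j\asymp N^{1-1/n}$.
* For the operator norm ball of real $a\times b$ matrices, $ab\ge2$, one has $\rho=a+b-2$, $m=1$ and $\mathbf Ef_j\asymp N^{1-2/(a+b)}$.
* For the nonnegative trigonometric polynomials of degree at most $k$ and mean $1$, one has $\rho=1$. The tangent faces are projectively equivalent to the corresponding body for $k-1$. Hence $m=k$ and $\mathbf Ef_j\asymp N^{1/3}(\log N)^{k-1}$.

A related question concerns the Hilbert metric $d_K$ on the interior of $K$, which is half the logarithm of the cross ratio. Let $\mathrm{Vol}$ be its Busemann or Holmes–Thompson volume, and let $B_K(x,R)$ be its balls. The exponential growth rate of $\mathrm{Vol}\,B_K(x,R)$ is called the volume entropy. It is at most $d-1$ [T], it need not be an integer [BBV], and it equals twice the flag approximability of $K$ [VW].

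Every boundary point lies in the relative interior of exactly one face. For subanalytic $K$, choose a subanalytic set containing one point from the relative interior of each proper face. Its dimension $h(K)$ does not depend on the choice, and we call it the *dimension of the space of faces*.

**Theorem 1.3.** *For every subanalytic convex body,*
$$\lim_{R\to\infty}\frac1R\log \mathrm{Vol}\,B_K(x,R)=h(K). \tag{1.4}$$
*In particular the volume entropy exists and is an integer.*

Our results concern orders of growth. We make no claim about limiting constants in (1.2) and (1.3), or about subexponential factors in (1.4).

Section 2 uses resolution of singularities to show that the leading term of a sublevel set volume can be localized to generic values of a parameter. Section 3 proves (1.2) up to arbitrarily small powers, uniformly in families. These two results are combined in Section 4 to prove Theorem 1.1. Theorem 1.3 is proved in Section 5.

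## 2. A localization theorem for sublevel sets

We say *definable* for globally subanalytic. We use freely the standard properties of definable sets [vdDM]: dimension theory, definable choice, smooth cell decomposition, Hardt triviality and the Łojasiewicz inequality. We also need the following three results.

**(A)** (Yomdin–Gromov parametrization; see [PW, Corollary 5.2].) Consider a definable family of subsets of a fixed ball, each of dimension at most $\rho$. Each member is the union of the images of a bounded number of definable maps on $(0,1)^\rho$ of bounded $C^2$ norm. The bounds depend only on the family.

**(B)** (Puiseux's theorem with parameters [P].) Let $f(\theta,\delta)$ be bounded and definable on $U\times(0,\delta_0)$, with $U$ open. Then there are a ball $U'\subset U$, an integer $k$ and $\delta_1>0$ such that $f(\theta,\delta^k)$ extends analytically to a neighborhood of $\overline{U'}\times[0,\delta_1]$.

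**(C)** ([LS].) A Hausdorff limit of members of a bounded definable family of compact sets is definable.

The first assertion of the next theorem is classical. It comes from reducing sublevel set integrals to monomial ones, as in [AGV] or [G]. The second assertion is the one that will determine the power of the logarithm.

**Theorem 2.1.** *Let $\Omega\subset\mathbf R^d$ be bounded, open and definable. Let $u:\Omega\to(0,\infty)$ and $\theta:\Omega\to\mathbf R^\rho$ be bounded, continuous and definable, with $\inf u=0$. Then there are $\beta>0$ and an integer $k\ge1$ such that*
$$|\{u<t\}|\asymp t^\beta(\log1/t)^{k-1}\qquad(t\to0). \tag{2.1}$$
*Suppose in addition that for every bounded definable $Z\subset\mathbf R^\rho$ with $\dim Z<\rho$, and every $\eta>0$,*
$$|\{u<t,\ \mathrm{dist}(\theta,Z)<t^\eta\}|=o(t^\beta). \tag{2.2}$$
*Then there is a ball $U_0\subset\mathbf R^\rho$ such that every nonempty open $U\subset U_0$ satisfies*
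$$|\{u<t,\ \theta\in U\}|\gtrsim_U t^\beta(\log1/t)^{k-1}. \tag{2.3}$$

**Proof.** Apply the uniformization theorem [BM, Theorem 0.1] to the closure of the graph of $(u,\theta)$. This gives a compact analytic manifold $\mathcal M$ of dimension $d$ and an analytic map $(X,\tilde u,\tilde\theta)$ from $\mathcal M$ onto that closure. Discard the components on which the Jacobian $J$ of $X$ vanishes identically. Then $\tilde u=u\circ X$ and $\tilde\theta=\theta\circ X$ almost everywhere. Also $|E|\asymp\int_{X^{-1}(E)}|J|$ for measurable $E\subset\Omega$, because the number of regular preimages of a point is bounded.

By resolution of singularities [H], we may assume that every point of $\mathcal M$ is the center of coordinates $z$ in which $\tilde u$ and $J$ are nonvanishing functions times monomials $z^a$ and $z^e$. At a zero of $\tilde u$, let $\beta'$ be the minimum of $(e_i+1)/a_i$ over the indices with $a_i>0$, and let $k'$ be the number of indices attaining it. On every sufficiently small neighborhood of that point,
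$$\int_{\{\tilde u<t\}}|J|\asymp t^{\beta'}(\log1/t)^{k'-1}. \tag{2.4}$$
Compactness gives (2.1), where $\beta$ is the least $\beta'$ and $k$ is the largest $k'$ occurring with it.

Choose a point where $(\beta',k')=(\beta,k)$, and let $I$ be the set of minimizing indices there. Let $\Delta$ be the part of a small closed coordinate box on which $z_i=0$ for all $i\in I$. Every point of $\Delta$ has the invariants $(\beta,k)$.

Put $Z=\tilde\theta(\Delta)$ and $\gamma=1/\sum_{i\in I}a_i$. Consider the part of the box where $|z_i|\le ct^\gamma$ for $i\in I$, with $c$ small. There $\tilde u<t$ and $\mathrm{dist}(\tilde\theta,Z)\lesssim t^\gamma$. Since $e_i+1=\beta a_i$ for $i\in I$, the integral of $|J|$ over this part is $\gtrsim t^\beta$. So (2.2), with $\eta<\gamma$, forces $\dim Z=\rho$.

Let $U_0$ be a ball in $Z$. Given an open $U\subset U_0$, apply (2.4) at a point of $\Delta$ that $\tilde\theta$ maps into $U$. This gives (2.3). ∎

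We will also need to move the points of a definable family of sets with bounded acceleration.

**Lemma 2.2.** *Let $F(\theta)$ be a bounded definable family of nonempty compact sets, indexed by an open set $U\subset\mathbf R^\rho$. There are a ball $U'\subset U$ and constants $C,\delta_1>0$ with the following property. For $\theta\in U'$, $p\in F(\theta)$, $0<\delta<\delta_1$ and $1\le i\le\rho$, there are points $p_\pm\in F(\theta\pm\delta e_i)$ with*
$$|p_++p_--2p|\le C\delta^2 .$$

**Proof.** We treat one $i$ at a time, shrinking the ball each time. Choose definably a point $p(\theta,\delta)\in F(\theta)$ that maximizes the distance from $2p$ to $F(\theta+\delta e_i)+F(\theta-\delta e_i)$. By (B), on some ball the maps $p(\cdot,\delta)$ have $C^2$ norms bounded independently of small $\delta$. On a smaller ball, the maximal distance is therefore at most
$$|p(\theta+\delta e_i,\delta)+p(\theta-\delta e_i,\delta)-2p(\theta,\delta)|\le C\delta^2. \qquad ∎$$

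## 3. A uniform estimate for the wet part

The *Macbeath region* of $x\in K$ is $M_K(x)=K\cap(2x-K)$, and we put $u_K(x)=|M_K(x)|$. One has $u_K\asymp v$, with constants depending only on $d$ [BaL]. So we may study $\{u_K<t\}$ in place of $K(t)$. When $K$ is a point, we put $u_K=1$ and use counting measure.

We call $K$ *normalized* if $B\subset K\subset dB$, where $B$ is the unit ball. By John's theorem an affine map achieves this. Let $\|x\|$ be the gauge of $K$. If $K$ is normalized and $\|x\|\le1-\epsilon$, then
$$x+\epsilon B\subset M_K(x),\qquad\text{so that}\qquad u_K(x)\gtrsim\epsilon^d. \tag{3.1}$$

**Lemma 3.1.** *For a definable convex body $K$, the number $\rho(K)$ is the least dimension of a definable family of half-spaces with intersection $K$. In particular, $\rho$ does not increase when $K$ is intersected with a polytope or an affine subspace.*

**Proof.** The regular points are dense in $\partial K$, so $\|x\|=\sup_{y\in Y(K)}\langle x,y\rangle$. Thus $Y(K)$ gives such a family.

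Conversely, suppose $K=\bigcap_{y\in Y'}\{\langle x,y\rangle\le1\}$. At a regular point $p$, some $y\in\overline{Y'}$ has $\langle p,y\rangle=1$. The supporting hyperplane at $p$ is unique, so $y=y(p)$. Hence $Y(K)\subset\overline{Y'}$. ∎

From now on we write
$$\alpha=\frac2{\rho+2}.$$

**Theorem 3.2.** *Let $\mathcal F$ be a definable family of convex bodies in $\mathbf R^d$, $d\ge1$, with $\rho(K)\le\rho$ for all $K\in\mathcal F$. For each $0<s<\alpha$ there is $C$ such that*
$$|\{u_K<t\}|\le C\,t^s|K|^{1-s}\qquad(K\in\mathcal F,\ t>0). \tag{3.2}$$

**Proof.** We use induction on $d$. The case $d=1$ is clear. The inequality is affinely invariant, and the normalized affine images of members of $\mathcal F$ form a definable family. So we may assume $K$ is normalized.

By (A), $Y(K)=\phi(Q)$, where $Q\subset\mathbf R^\rho$ is a union of boundedly many open unit cubes with disjoint closures and $\phi$ has bounded $C^2$ norm. Extend $\phi$ to $\overline Q$ by continuity. Every $x$ then satisfies $\|x\|=\langle x,\phi(\theta)\rangle$ for some $\theta\in\overline Q$.

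Fix $0<\epsilon\le1/8$ and a set $S\subset\overline Q$. Define
$$X=\{x:\ \epsilon\le1-\|x\|<2\epsilon,\ \ \|x\|=\langle x,\phi(\theta)\rangle\text{ for some }\theta\in S\}.$$
Divide $\overline Q$ into cubes of side comparable to $c\sqrt\epsilon$, with $c$ small, and let $n$ be the number of these cubes that meet $S$. We claim that
$$|\{x\in X:u_K(x)<t\}|\lesssim t^s n^s\epsilon^{1-s}. \tag{3.3}$$

We approximate $K$ by a polyhedron, using a $\sqrt\epsilon$-net as in Dudley's method [D]. Let $Y_\epsilon$ be the set of images under $\phi$ of the corners of the $n$ cubes, and let $g(x)=\max_{y\in Y_\epsilon}\langle x,y\rangle$. Then $g(x)\le\|x\|$. By multilinear interpolation, each point of $\phi(S)$ lies within $\epsilon/d$ of the convex hull of $Y_\epsilon$. Hence $g\ge1-3\epsilon$ on $X$, and $X$ is covered by the convex sets
$$E_y=\{x\in K:\ g(x)=\langle x,y\rangle\ge1-3\epsilon\},\qquad y\in Y_\epsilon .$$
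These sets have disjoint interiors and lie in $\{1-3\epsilon\le\|x\|\le1\}$, so $\sum|E_y|\lesssim\epsilon$. Discard those of volume zero. For each remaining one, $|y|\asymp1$, and we choose a parallelepiped $\Pi_y\supset E_y$ with $|\Pi_y|\lesssim|E_y|$.

Consider the sections
$$L=L_{y,\tau}=K\cap\Pi_y\cap\{\langle x,y\rangle=\tau\},\qquad 1-3\epsilon\le\tau\le1 .$$
Those with nonempty relative interior belong to a single definable family of $(d-1)$-dimensional bodies, which depends only on $\mathcal F$. By Lemma 3.1 they satisfy $\rho(L)\le\rho$.

If $x\in X\cap L$, then $M_K(x)$ contains both $M_L(x)$ and $x+\epsilon B$. Therefore $u_K(x)\gtrsim\epsilon\,u_L(x)$. The induction hypothesis and Hölder's inequality give
$$|\{x\in X\cap E_y:u_K<t\}|\lesssim\int_{1-3\epsilon}^1(t/\epsilon)^s|L_{y,\tau}|^{1-s}\,d\tau\lesssim t^s|\Pi_y|^{1-s}.$$
There are $O(n)$ values of $y$. Summing over them with Hölder's inequality proves (3.3).

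Now take $S=\overline Q$, so that $n\lesssim\epsilon^{-\rho/2}$. The right side of (3.3) is then $O(t^s\epsilon^{1-s/\alpha})$, which is summable over dyadic $\epsilon$. On the remaining part of $K$ one has $u_K\gtrsim1$ by (3.1). This proves (3.2). ∎

The same argument gives a gain near any lower-dimensional set of tangent hyperplanes. Fix a normalized $K$ with $\rho=\rho(K)\ge1$, and take $\phi$ and $Q$ as above. Choose a definable map $\Theta:Y(K)\to Q$ with $\phi\circ\Theta=\mathrm{id}$. For almost every $x\in K$ the point $x/\|x\|$ is regular, and we set
$$\theta(x)=\Theta\big(y(x/\|x\|)\big). \tag{3.4}$$

**Lemma 3.3.** *For every bounded definable $Z\subset\mathbf R^\rho$ with $\dim Z<\rho$, and every $\eta>0$,*
$$|\{u_K<t,\ \mathrm{dist}(\theta,Z)<t^\eta\}|=o(t^\alpha).$$

**Proof.** Apply (3.3) with $S=\{\theta\in\overline Q:\mathrm{dist}(\theta,Z)<t^\eta\}$. The $r$-neighborhood of $Z$ has volume $O(r)$, so $n\lesssim\epsilon^{-\rho/2}(t^\eta+\sqrt\epsilon)$. By (3.1), only $\epsilon\lesssim t^{1/d}$ contribute. Summing over dyadic $\epsilon$ gives the bound
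$$C_s\,t^s\big(t^\eta+t^{1/(2d)}\big)^s .$$
This is $o(t^\alpha)$ when $s$ is close enough to $\alpha$. ∎

## 4. Proof of Theorem 1.1

If $\rho=0$, then $K$ is a polytope and (1.2) is proved in [BaL]. We therefore assume that $\rho=\rho(K)\ge1$ and that $K$ is normalized.

**Definition.** A *chart* is a definable $C^3$ embedding $\phi$, from a neighborhood of the closure of an open ball $U\subset\mathbf R^\rho$ into $Y(K)$, with the following properties.

1. The image of $\phi$ is open in $Y(K)$.
2. Each $\phi(\theta)$ equals $y(p)$ for some regular point $p$ of rank $\rho$.
3. The face $F(\theta):=F(\phi(\theta))$ depends continuously on $\theta$.

The normals at regular points of smaller rank form a set of dimension less than $\rho$. So by cell decomposition and Hardt triviality, any injective definable map from a ball in $\mathbf R^\rho$ into $Y(K)$ restricts to a chart on some smaller ball. In particular, every $\rho$-dimensional definable subset of $Y(K)$ contains the image of a chart.

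Given a chart, put
$$\ell_\theta(x)=1-\langle x,\phi(\theta)\rangle,\qquad H(\theta,x)=\big(\partial_{\theta_i}\partial_{\theta_j}\ell_\theta(x)\big)_{i,j=1}^\rho .$$
The function $\ell_\theta$ is nonnegative on $K$, and $H$ is linear in $x$.

**Lemma 4.1.** *Let $\phi$ be a chart. Write $F=F(\theta)$ and $x=(1-\epsilon)p$, where $\theta\in U$, $p$ lies in the relative interior of $F$, and $0<\epsilon<1/2$.*

*(a) One has $\dim F=d-1-\rho$, and $H(\theta,p)$ is positive definite. The map $(\epsilon,\theta,p)\mapsto x$ is injective, and*
$$dx\asymp\det H(\theta,p)\;dp\,d\theta\,d\epsilon .$$

*(b) For each $\theta$ there are $C,A\ge1$ such that*
$$u_K(x)\le C\epsilon^{1+\rho/2}u_F(p)\qquad\text{whenever }u_F(p)\ge C\epsilon^{1/A}.$$

*(c) After replacing $U$ by a suitable smaller ball, one has*
$$u_K(x)\gtrsim\epsilon^{1+\rho/2}\det H(\theta,p)\,u_F(p),$$
*uniformly in $\theta$, $p$ and small $\epsilon$.*

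**Proof.** (a) For $q\in F$, the function $\theta'\mapsto\ell_{\theta'}(q)$ has a minimum at $\theta$. Therefore
$$\langle q,\phi\rangle=1,\qquad\langle q,\partial_j\phi\rangle=0,\qquad H(\theta,q)\ge0. \tag{4.1}$$
Since $\phi$ is an immersion, it follows that $\phi,\partial_1\phi,\dots,\partial_\rho\phi$ are linearly independent. So the linear map
$$T\xi=\big(\langle\xi,\phi\rangle,\langle\xi,\partial_1\phi\rangle,\dots,\langle\xi,\partial_\rho\phi\rangle\big)$$
is onto $\mathbf R^{\rho+1}$, and $F$ lies in the affine space $T^{-1}(1,0)$, which has dimension $d-1-\rho$.

Let $q\in F$ be a regular point of rank $\rho$. The face $F$ contains the fiber of the Gauss map through $q$, which also has dimension $d-1-\rho$. Thus $F$ spans $T^{-1}(1,0)$.

Near $q$, write $y(q')=\phi(\vartheta(q'))$ with $\vartheta$ of class $C^1$. Differentiate the second identity in (4.1) along a tangent vector $\xi$ to $\partial K$ at $q$. This gives
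$$(\langle\xi,\partial_j\phi\rangle)_j=H(\theta,q)\,d\vartheta(\xi).$$
The left side ranges over all of $\mathbf R^\rho$, so $H(\theta,q)$ is invertible. By (4.1) and linearity, $H(\theta,\cdot)$ is positive definite on the relative interior of $F$.

Different values of $\theta$ give different faces, because the supporting hyperplane at a regular point is unique. Relative interiors of different faces are disjoint, and injectivity follows.

Finally, parametrize $T^{-1}(1,0)$ by isometries $w\mapsto p(\theta,w)$ that are $C^1$ in $\theta$. The $w$-derivatives span $\ker T$. Moreover $Tp=(1,0)$, and differentiating (4.1) gives $T\partial_{\theta_i}p=(0,H_i)$, where $H_i$ is the $i$th row of $H(\theta,p)$. The formula for $dx$ follows.

For (b) and (c), let $\mathcal C=M_K(x)-x$. This convex body is symmetric, so by [RoS],
$$u_K(x)\asymp|\mathcal C\cap\ker T|\cdot|T\mathcal C| . \tag{4.2}$$

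(b) On $M_K(x)$ we have $0\le\ell_\theta\le2\epsilon$. For $z\in K$, the function $\theta'\mapsto\ell_{\theta'}(z)$ is nonnegative with bounded second derivatives, so $|\nabla_\theta\ell_\theta(z)|\lesssim\ell_\theta(z)^{1/2}$. Hence $|T\mathcal C|\lesssim\epsilon^{1+\rho/2}$. If $F$ is a point, we are done.

Otherwise, the Łojasiewicz inequality gives $\mathrm{dist}(z,F)\lesssim\ell_\theta(z)^{1/A}$ on $K$, for some $A\ge1$. So if $\xi\in\mathcal C\cap\ker T$, the points $p\pm\xi$ of the affine hull of $F$ lie within $C'\epsilon^{1/A}$ of $F$. The distance from $p$ to the relative boundary of $F$ is $\gtrsim u_F(p)$, and it is at least $C'\epsilon^{1/A}$ if $C$ is large. Then
$$p\pm\xi\in F+(F-p),\qquad\text{that is,}\qquad p\pm\xi/2\in F .$$
Thus $|\mathcal C\cap\ker T|\lesssim u_F(p)$, and (b) follows from (4.2).

(c) The set $\mathcal C\cap\ker T$ contains $(1-\epsilon)(M_F(p)-p)$, so its volume is $\gtrsim u_F(p)$.

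Shrink $U$ so that Lemma 2.2 applies, and take $\delta=c\sqrt\epsilon$ with $c$ small. For each $i$, let $p_\pm$ be given by that lemma, and put $\xi_i=(1-\epsilon)(p_+-p_-)/2$. Then
$$x\pm\xi_i\in(1-\epsilon)(K+\epsilon B)\subset K,$$
so $\xi_i\in\mathcal C$. In particular $|\langle\xi_i,\phi\rangle|\le\epsilon$.

Expanding the identity $\langle p_\pm,\partial_j\phi(\theta\pm\delta e_i)\rangle=0$ gives
$$\langle p_\pm,\partial_j\phi(\theta)\rangle=\pm\delta H_{ij}(\theta,p_\pm)+O(\delta^2).$$
Since $H$ is linear and $p_++p_-=2p+O(\delta^2)$, we obtain
$$T\xi_i=(1-\epsilon)(0,\delta H_i)+O(\epsilon).$$
By (3.1), $T\mathcal C$ contains a ball of radius $\asymp\epsilon$ about the origin. Hence a fixed dilate of $T\mathcal C$ contains $\pm(\epsilon,0)$ and all the points $\pm(0,\delta H_i)$. It follows that $|T\mathcal C|\gtrsim\epsilon\,\delta^\rho\det H(\theta,p)$, and (4.2) completes the proof. ∎

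We prove the lower bound first. To make the induction close, we allow weights of the kind that appear in Lemma 4.1(a).

**Lemma 4.2.** *Let $\rho\ge1$, and let $G$ be a point or a definable convex body with $\rho(G)\le\rho$. Let $\omega=\prod_k\det H^{(k)}$ be a finite, possibly empty, product. Assume each $H^{(k)}$ is an affine map into the symmetric $\rho\times\rho$ matrices that is positive definite on the relative interior of $G$. Then*
$$\liminf_{\tau\to0}\ (\log1/\tau)^{-m_\rho(G)}\int_{\{u_G>\tau\}}\omega\,u_G^{-\alpha}>0. \tag{4.3}$$

**Proof.** We use induction on $d=\dim G$. The statement is trivial if $m_\rho(G)=0$. So let $m=m_\rho(G)\ge1$ and normalize $G$.

We first show that the weights remain positive on generic faces. Let $y\in Y(G)$, and suppose $H^{(k)}$ is singular at a relative interior point of $F(y)$, with null vector $\zeta$. The affine function $\zeta^TH^{(k)}\zeta$ is nonnegative on $G$ and positive at the origin, and it vanishes on all of $F(y)$. Since $F(y)$ contains a regular point, the zero set of this function is the hyperplane $\{\langle x,y\rangle=1\}$. Thus $y$ is determined by the line $\mathbf R\zeta$, and such $y$ form a set of dimension at most $\rho-1$.

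We can therefore choose a chart on which $m_\rho(F(\theta))\ge m-1$ and every $H^{(k)}$ is positive definite on the relative interior of $F(\theta)$. Note that $\omega((1-\epsilon)p)\gtrsim\omega(p)$ for $\epsilon<1/2$, because $H^{(k)}((1-\epsilon)p)\ge H^{(k)}(p)/2$. By Lemma 4.1(a), the integral in (4.3) is $\gtrsim\int_UI_\theta(\tau)\,d\theta$, where
$$I_\theta(\tau)=\int_{F(\theta)}\int_0^{1/2}\mathbf 1_{\{u_G(x)>\tau\}}\;\omega(p)\det H(\theta,p)\;u_G(x)^{-\alpha}\,d\epsilon\,dp,\qquad x=(1-\epsilon)p .$$

Fix $\theta$, take $A$ from Lemma 4.1(b), and fix $0<\gamma<1/(4dA)$. Restrict the integration to
$$\tau^{1/(2d)}<\epsilon<\tau^{1/(4d)},\qquad u_F(p)>\tau^\gamma .$$
For small $\tau$, (3.1) gives $u_G(x)>\tau$ on this region, and Lemma 4.1(b) gives $u_G(x)^{-\alpha}\gtrsim_\theta\epsilon^{-1}u_F(p)^{-\alpha}$. Consequently
$$I_\theta(\tau)\gtrsim_\theta\log(1/\tau)\int_{\{u_F>\tau^\gamma\}}\omega(p)\det H(\theta,p)\,u_F(p)^{-\alpha}\,dp .$$
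The induction hypothesis applies to $F$ with the weight $\omega\det H(\theta,\cdot)$. It shows that $\liminf I_\theta(\tau)(\log1/\tau)^{-m}>0$ for every $\theta\in U$. Fatou's lemma now gives (4.3). ∎

**Proof of Theorem 1.1.** We fix $\rho\ge1$ and use induction on $d$. Write $m=m(K)$.

The function $u_K$ is comparable to a definable function $u$, namely the largest volume of a simplex contained in $M_K(x)$. Let $\Omega$ be an open definable subset of $K$ of full measure on which $u$ and the map $\theta$ of (3.4) are continuous. By Theorem 2.1,
$$|\{u_K<t\}|\asymp t^\beta(\log1/t)^{k-1}$$
for some $\beta$ and $k$. We must show that $\beta=\alpha$ and $k=m$.

Theorem 3.2 gives $\beta\ge\alpha$. If $\beta>\alpha$, then $u_K^{-\alpha}$ would be integrable, contradicting Lemma 4.2 with $\omega=1$. So $\beta=\alpha$. It follows that $\int_{\{u_K>\tau\}}u_K^{-\alpha}\asymp(\log1/\tau)^k$, and Lemma 4.2 gives $k\ge m$.

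It remains to show that $k\le m$. Lemma 3.3 verifies (2.2), so there is a ball $U_0$ for which (2.3) holds. The definable set $\Theta(Y(K))$ is dense in $U_0$, so it contains a smaller ball, and $\phi$ is injective on that ball. Shrinking further, we obtain a ball $U\subset U_0$ such that:

* $\phi$ is a chart on $U$;
* Lemma 4.1(c) holds on $U$;
* $m_\rho(F(\theta))\le m-1$ for all $\theta\in U$.

The last condition can be met because, by the definition of $m$, it fails only on a set of dimension less than $\rho$.

Almost every $x$ with $\theta(x)\in U$ has the form $(1-\epsilon)p$, with $p$ in the relative interior of $F(\theta(x))$. If also $u_K(x)<t$ and $t$ is small, then $\epsilon$ is small by (3.1). Fix $\theta$ and $p$, and put $D=\det H(\theta,p)$. By Lemma 4.1(c), the values of $\epsilon$ for which $u_K(x)<t$ form a set of length
$$\lesssim\min\big(1,(t/(Du_F(p)))^\alpha\big).$$
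The Jacobian is $\asymp D$, and $D\lesssim1$ and $\alpha<1$. Hence for every ball $U'\subset U$,
$$|\{u_K<t,\ \theta\in U'\}|\lesssim\int_{U'}\Phi_t(\theta)\,d\theta,\qquad \Phi_t(\theta)=\int_{F(\theta)}\min\big(1,(t/u_{F(\theta)})^\alpha\big)\,dp. \tag{4.4}$$

For each fixed $\theta\in U$ we claim that
$$\Phi_t(\theta)\lesssim_\theta t^\alpha(\log1/t)^{m-1}\qquad(0<t<1/2). \tag{4.5}$$
This is clear if $F=F(\theta)$ is a point. If $\rho(F)<\rho$, Theorem 3.2 shows that $u_F^{-\alpha}$ is integrable, so $\Phi_t(\theta)\lesssim_\theta t^\alpha$. If $\rho(F)=\rho$, the induction hypothesis gives
$$|\{u_F<\tau\}|\lesssim\tau^\alpha(\log1/\tau)^{m(F)-1}.$$
Summing over dyadic $\tau$ yields $\Phi_t(\theta)\lesssim_\theta t^\alpha(\log1/t)^{m(F)}$, and $m(F)\le m-1$. This proves (4.5).

Each $\Phi_t$ is continuous in $\theta$, since $F(\theta)$ varies continuously and has constant dimension. So the set of $\theta$ at which (4.5) holds with a given constant is closed in $U$. By Baire's theorem, (4.5) holds with a single constant on some ball $U'\subset U$. Applying (2.3) and (4.4) on $U'$ gives
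$$t^\alpha(\log1/t)^{k-1}\lesssim t^\alpha(\log1/t)^{m-1}.$$
Thus $k\le m$, and the theorem follows. ∎

## 5. Proof of Theorem 1.3

The limit in (1.4) does not depend on the base point. We use three elementary properties of the Hilbert metric, together with a normalization.

* Segments are geodesics, and $d_K(0,(1-\epsilon)p)=\frac12\log(1/\epsilon)+O(1)$ for $p\in\partial K$.
* If $x\pm2\xi\in K$, then $d_K(x,x+\xi)\le\frac12\log3<1$.
* If $\ell$ is affine, nonnegative on $K$ and not identically zero, then $d_K(x,x')\ge\frac12\log(\ell(x')/\ell(x))$.
* For every interior point $x$, some projective map sends $K$ to a normalized body and $x$ to $0$. This is Benzécri's normalization [Be]; it is obtained by putting the polar of $K-x$ in John's position.

By the last property, the volume of any ball of radius $R$ lies between two positive constants depending only on $R$ and $d$.

We next parametrize the boundary. Let $\mathcal T$ be the set of representatives of faces that defines $h=h(K)$. For $p\in\mathcal T$, choose definably a matrix $V$ whose columns are a basis for the direction space of the face of $p$. For each closed ball $b$ with rational center and radius, consider the definable set of those $p\in\mathcal T$ for which $p+V(5b)$ lies in the relative interior of the face. Here $5b$ is the concentric dilate of $b$.

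Decomposing these sets into $C^2$ cells shows that $\partial K$ is a countable union of *patches*
$$\{P(\theta,w):\theta\in Q,\ w\in b\},\qquad P(\theta,w)=p(\theta)+V(\theta)w. \tag{5.1}$$
In each patch, $Q$ is a closed cube of dimension at most $h$, and $p$ and $V$ are $C^2$ near $Q$. For $\theta$ near $Q$, the set $P(\theta,5b)$ lies in the relative interior of a face $F_\theta$, and different values of $\theta$ give different faces. At least one patch has $\dim Q=h$.

**Lemma 5.1.** *The number $h(K)$ is the maximum of $\dim\mathrm{ext}(K\cap L)$ over affine subspaces $L$ meeting the interior of $K$, where $\mathrm{ext}$ denotes the set of extreme points. If a convex body $G$ is a Hausdorff limit of projective images of $K$, then $G$ is definable and $h(G)\le h(K)$.*

**Proof.** Distinct extreme points of $K\cap L$ lie in the relative interiors of distinct faces of $K$. So $\dim\mathrm{ext}(K\cap L)\le h$.

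For the converse, take a patch with $\dim Q=h$ and a point $P(\theta_0,w_0)$, with $w_0$ the center of $b$. Choose a subspace $L$ through this point and the origin that is complementary to the range of $V(\theta_0)$. For $\theta$ near $\theta_0$, the face $F_\theta$ meets $L$ in exactly one point, which lies in its relative interior. These points are distinct extreme points of $K\cap L$, so $\dim \mathrm{ext}(K\cap L)\ge h$.

Now let $G_n\to G$, with each $G_n$ a projective image of $K$. Then $h(G_n)=h$, and $G$ is definable by (C). If $L$ meets the interior of $G$, then $G_n\cap L\to G\cap L$. By (A), each set $\mathrm{ext}(G_n\cap L)$ is covered by $C\delta^{-h}$ balls of radius $\delta\le1$, with $C$ independent of $n$. A subsequential Hausdorff limit of their closures has the same property. The convex hull of that limit is $G\cap L$, so the limit contains $\mathrm{ext}(G\cap L)$. Therefore $\dim\mathrm{ext}(G\cap L)\le h$. ∎

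**Lemma 5.2.** *Let $G$ be a normalized definable body and let $a>h(G)$. There are finitely many interior points $x_i$ such that every ray from $0$ meets one of the open balls $B_G(x_i,1)$, and the distances $R_i=d_G(0,x_i)$ satisfy*
$$R_i>3,\qquad\sum_ie^{-a(R_i-2)}<\tfrac12. \tag{5.2}$$

**Proof.** Fix a patch (5.1) of $\partial G$, and let $w_0$ be the center of $b$. Let $p=P(\theta,w_0)$ and $q=P(\theta',w)$, where $|\theta'-\theta|\le c\sqrt\epsilon$ and $w\in b$. Put $q_0=P(\theta,w)$. Then
$$p\pm2(q-p)=\tfrac12\big[q_0\pm4(q-q_0)\big]+\tfrac12\big[2p-q_0\pm4(q_0-p)\big].$$
The first bracket equals $P(\theta\pm4(\theta'-\theta),w)+O(c^2\epsilon)$, and the second lies in $P(\theta,5b)$. So for small $c$ and $\epsilon$,
$$(1-\epsilon)\big(p\pm2(q-p)\big)\in(1-\epsilon)(G+\epsilon B)\subset G .$$
Hence $(1-\epsilon)q\in B_G((1-\epsilon)p,1)$.

The rays through the patch therefore meet $O(\epsilon^{-h(G)/2})$ unit balls whose centers are at distance $\frac12\log(1/\epsilon)+O(1)$ from $0$. These balls contribute $O(\epsilon^{(a-h(G))/2})$ to the sum in (5.2). Choose $\epsilon$ separately for each of the countably many patches, so that the total is less than $1/2$ and all the distances exceed $3$. The rays meeting a given open ball form an open set, so finitely many of the balls suffice. ∎

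**Proof of Theorem 1.3.** We begin with the upper bound. Fix $a>h$, and let $\mathcal K$ be the closure of the set of normalized projective images of $K$. This set is compact. By Lemma 5.1, Lemma 5.2 applies to each of its members.

The conclusion of Lemma 5.2 persists, with the same points $x_i$, when $G$ is perturbed slightly. So by compactness there is $R_0$ such that it holds for every $G\in\mathcal K$ with all $R_i\le R_0$.

Let $\mathcal V(R)=\sup_x\mathrm{Vol}\,B_K(x,R)$, and put $\mathcal V_0=\mathcal V(R_0+1)$. Given $x$, send $(K,x)$ projectively to $(G,0)$ with $G\in\mathcal K$. If $R_0+1<d_G(0,z)<R$, then the segment $[0,z]$ meets some $B_G(x_i,1)$, and hence $d_G(x_i,z)<R-R_i+2$. Thus
$$\mathrm{Vol}\,B_K(x,R)\le\mathcal V_0+\sum_i\mathcal V(R-R_i+2).$$
By (5.2) and induction on $\lceil R\rceil$, we get $\mathcal V(R)\le2\mathcal V_0e^{aR}$. Since $a>h$ was arbitrary, the upper limit in (1.4) is at most $h$.

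For the lower bound we may assume $h\ge1$. Choose $L$ with $\dim\mathrm{ext}(K\cap L)=h$, put $K'=K\cap L$, and move the origin to the relative interior of $K'$. Let $E_n$ be the set of $p\in K'$ that lie on the boundary of a Euclidean ball in $L$, of radius at most $n$, containing $K'$. The union $E=\bigcup_nE_n$ is definable.

Taking the points of $K'$ farthest from distant centers shows that $K'$ is the convex hull of $\overline E$. So $\overline E\supset\mathrm{ext}\,K'$, and some $E_n$ has dimension at least $h$. For any fixed $A$ and small $\epsilon$, this $E_n$ contains $\gtrsim_A\epsilon^{-h/2}$ points at mutual distances at least $A\sqrt\epsilon$.

Let $p$ and $q$ be two of these points. Let $\nu$ be the outer unit normal at $p$ of its enclosing ball, and put $\ell(z)=\langle p-z,\nu\rangle$. Then $\ell\ge0$ on $K'$, and
$$\ell((1-\epsilon)p)\lesssim\epsilon,\qquad \ell((1-\epsilon)q)\ge\frac{|p-q|^2}{4n}\ge\frac{A^2\epsilon}{4n}.$$
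The metrics $d_K$ and $d_{K'}$ agree on $K'$. So if $A$ is large, the unit balls of $d_K$ about the points $(1-\epsilon)p$ are pairwise disjoint. They all lie in $B_K(0,\frac12\log(1/\epsilon)+O(1))$. It follows that $\mathrm{Vol}\,B_K(0,R)\gtrsim e^{hR}$, which completes the proof. ∎
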